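# On the rigidity of Levi-degenerate boundaries of bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification:* 32M15, 32V40, 32S30, 53C10, 17C50.

## 1. Introduction

Let $D\subset\mathbb C^n$ be an irreducible bounded symmetric domain and $X$ a real-analytic, possibly singular, real hypersurface. We ask how much must be known about $X$ in order to conclude that it is biholomorphically equivalent to the boundary of $D$.

For domains of tube type and higher rank, Kaup and Zaitsev [12] proved that local CR-equivalences of the Levi degenerate boundary extend to global transformations. An equivalence with $\partial D$ is therefore essentially unique. Its existence is another matter. Already the sphere has infinitely many local moduli [5]. At smooth boundary points of higher rank domains there are also inequivalent perturbations, even when the rank of the Levi form is kept fixed, compare [11], [13] and Remark 6.3. Gregorovič [8] recognizes the symmetric boundaries under the assumption that the Levi forms of first and second order are those of the model at every point. In several cases further curvature invariants must vanish.

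We show that none of this is needed near a *singular* point. As a basic example, let $z$ run through the complex $r\times r$-matrices. The hypersurface $\det(z+z^*)=0$ contains the boundary of the tube over the positive definite matrices, and its Levi form has rank $2r-2$. Let $r\ge3$ and let
$$\rho(z)=\det(z+z^*)+O(|z|^{r+1})$$
be any real-analytic function whose zero set has Levi rank at most $2r-2$. Then, after a biholomorphic change of coordinates and multiplication by a unit, the remainder vanishes identically. Thus the tangent cone at one point and one integer determine the hypersurface. Nothing is assumed about nearby singularities, pseudoconvexity or symmetries.

In general, let $D$ have rank at least $2$, and consider real-analytic perturbations of its defining polynomial that do not raise the Levi rank. Our results are the following.

* If $D$ is not a Lie ball, every small perturbation near an arbitrary singular boundary point is induced by a biholomorphic map (Theorem 4.1). At Shilov boundary points the same holds for every perturbation of higher order, small or not (Theorem 6.1).
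* For Lie balls there are local moduli, and we determine them. The Levi degenerate hypersurface germs with the light cone tube as tangent cone correspond exactly to the germs of real-analytic conformal Lorentz structures (Theorem 6.2).
* Every small perturbation along the whole boundary is induced by a biholomorphic map of a neighbourhood of $\overline D$. This holds for all $D$ of rank at least $2$, including the Lie balls (Theorem 4.2).

For the unit ball the condition on the Levi rank is void, and there is no rigidity.

The closest earlier result of this kind known to us is the Morse lemma of Burns and Gong [3] for singular Levi-flat hypersurfaces, see also [7]. It concerns Levi rank $0$. A projective relative is the rigidity of the determinant among hypersurfaces with degenerate dual variety [15].

The proof studies the Gauss images of the Segre varieties. Near a singular point such an image contains a complete conic, and this forces its perturbations to be algebraic (Section 3). We obtain a holomorphic field of cones in the ambient space (Section 4), which turns out to be flat (Section 5). The recognition of Hermitian symmetric spaces by such fields goes back to Ochiai [18] and Hwang and Mok [10]. The involutivity that removes the torsion has been studied by Merkulov [17]. The global statement for Lie balls uses a theorem of Belgun [1].

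## 2. Preliminaries

Let $E$ be a complex vector space of dimension $n$ and $\overline E$ its conjugate. A real-valued real-analytic function on $E$ can be written $\rho(z)=F(z,z)$ with $F$ holomorphic near the diagonal of $E\times\overline E$. This *polarization* $F$ is *Hermitian*, that is, $F(w,z)=\overline{F(z,w)}$. We say that $\rho_k\to\rho$ *near a compact set* $K$ if the polarizations converge uniformly on a common neighbourhood of $\{(z,z):z\in K\}$. We say that $\rho$ has *Levi rank* $\le m$ if the Levi form of its zero set has rank $\le m$ wherever $d\rho\ne0$.

Let $F$ be any holomorphic function on an open subset of $E\times\overline E$. A zero of $F$ is *regular* if both partial differentials $F_z\in E^*$ and $F_w$ are nonzero there. The subsets of the zero set on which $z$ is constant are its *slices*. On a slice we have the *Gauss map* $w\mapsto[F_z(z,w)]\in\mathbb P(E^*)$. At a regular zero its rank is
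$$\operatorname{rank}B(F)-2,\qquad B(F):=\begin{pmatrix}0&F_w\\F_z&F_{zw}\end{pmatrix}.$$
For Hermitian $F$ and $w=z$ this is the rank of the Levi form.

Throughout, $D\subset E$ is an irreducible bounded symmetric domain of rank $r\ge2$ in its convex circular realization. For the following facts see [6], [16], [21]. Let $Z\supset E$ be the compact dual and $L:=\operatorname{Aut}(Z)^0$, with Lie algebra $\mathfrak l=\mathfrak l^{-1}\oplus\mathfrak l^0\oplus\mathfrak l^1$. Let $H\subset\operatorname{GL}(E)$ be the connected group with Lie algebra $\mathfrak l^0$. The domain $D$ is a *Lie ball* if $Z$ is a quadric.

Denote by $C\subset\mathbb P(E^*)$ the closed $H$-orbit and put
$$m:=\dim C.$$
The affine cone $\widehat C$ consists of the functionals $(\,\cdot\,|v)$ with $v$ of rank $\le1$. The constant field of cones $\widehat C$ over $E$ extends to an $L$-invariant field in $T^*Z$.

Let $\sigma$ be the conjugation of $L$ with respect to $\operatorname{Aut}(D)^0$. Then $L$ acts holomorphically on $Z\times\overline Z$ by $g(z,w)=(gz,\sigma(g)w)$. Fix a frame $e_1,\dots,e_r$ and put $c_j:=e_1+\dots+e_j$. The orbits are $O_j:=L(c_j,c_j)$ for $0\le j\le r$, and $\overline{O_j}=\bigcup_{i\ge j}O_i$. In $E\times\overline E$ the hypersurface $\Sigma:=\overline{O_1}$ is defined by an irreducible Hermitian polynomial $h$, the generic norm. The boundary $\partial D$ lies in the zero set of
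$$\rho_D(z):=h(z,z).$$
A point $a\in\partial D$ is *regular* if $(a,a)\in O_1$, and *singular* otherwise. The regular points form a connected dense subset of $\partial D$.

Let $E_1$ be the Peirce $1$-space of $c=c_j$. It is a Jordan algebra with unit $c$, involution $*$ and generic norm $\Delta$ of degree $j$. With the Peirce projection $\pi:E\to E_1$ we have
$$h(z,w)=\Delta(\pi z)\,\Delta\big((\pi z)^{-1}-w^*\big)\qquad(w\in E_1,\ \pi z\text{ invertible}).\tag{2.1}$$
In particular $h(z,c)=\Delta(c-\pi z)$.

**2.2 Lemma.** *The following holds in $E\times\overline E$.*

(i) *$\Sigma$ is normal. Its smooth part is $O_1$ and consists of regular zeros. On every slice of $O_1$ the Gauss map is a submersion into $C$. In particular, $\partial D$ has Levi rank $m$.*

(ii) *For every $(a,b)\in O_2$ there are a smooth conic $\kappa\subset C$ and a holomorphic germ $\iota:(\widehat\kappa,0)\to(\overline E,b)$ such that $(a,\iota(\xi))\in O_1$ and $[h_z(a,\iota(\xi))]=[\xi]$ for $\xi\ne0$. For distinct $y,y'\in\kappa$, the orbit of $y'$ under the stabilizer $H_y$ is open in $C$.*

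(iii) *The Hessian of $h$ is nondegenerate transversally to $O_2$. For every point of $O_2$ there is a quadratic form $q$ vanishing on $\widehat C$ such that $q(h_z)/h$ is a unit at that point.*

*Proof.* By invariance it suffices to consider the points $(c_j,c_j)$. By (2.1) and Hermitian symmetry, $(c_1,c_1)$ is regular with $h_z\in\widehat C$, while $dh=0$ at $(c_j,c_j)$ for $j\ge2$. The Gauss map is equivariant under the stabilizer of $z$, which is transitive on the slice of $O_1$ and on $C$. Hence it is a submersion.

Now let $c=c_2$. Then $\Delta$ is a nondegenerate quadratic form and $\dim E_1\ge3$. From $h(z,c)=\Delta(c-\pi z)$ we see that $O_2$ has codimension $\dim E_1$ and that the Hessian is transversally nondegenerate. So the hypersurface $\Sigma$ is smooth in codimension one and hence normal.

The image of the differential of $h_z$ at $(c,c)$ contains $E_1^*\circ\pi$, which does not lie in $\widehat C$. Since the ideal of $C$ is generated by quadrics [20], some $q(h_z)$ vanishes to order exactly $2$ at $(c,c)$. It is a multiple of $h$, which has the same order. This proves (i) and (iii).

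For $v\in E_1$ with $\Delta(v)=0$, formula (2.1) gives $h_z(c,c-v^*)=-d\Delta_v\circ\pi$. The right side is linear and injective in $v$. Restricting $v$ to a nondegenerate $3$-dimensional subspace, we obtain $\kappa$ and $\iota$. Distinct points of $\kappa$ correspond to non-orthogonal null lines. The connected structure group of $E_1$, which is induced by a subgroup of $H$, moves these to $\mathbb Ce_1$ and $\mathbb Ce_2$. The operators $z\mapsto\{xe_2z\}$, $x\in E$, belong to $\mathfrak l^0$ and annihilate $e_1$. Their values at $e_2$ fill the tangent space of the rank one cone. This proves (ii). □

For a sequence of functions $F_k$ we always write $\Sigma_k$ for the zero set of $F_k$. Convergence of holomorphic maps is locally uniform, and finitely many members of a sequence are discarded whenever necessary.

**2.3 Lemma.** *Let $F_k\to h$ on an open set $\mathcal U$ with $\Sigma\cap\mathcal U$ connected, and let $x_k\in\Sigma_k$ converge to a point of $O_1\cap\mathcal U$. Let $\mathcal U'\Subset\mathcal U$. For large $k$, every holomorphic function on $\mathcal U$ vanishing on the germ $(\Sigma_k,x_k)$ is divisible by $F_k$ on $\mathcal U'$. If a sequence of such functions converges, so do the quotients.*

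*Proof.* By normality $O_1\cap\mathcal U$ is connected. Near any compact connected subset of it, $\Sigma_k$ is for large $k$ a connected smooth graph with $dF_k\ne0$. If the subset contains $\lim x_k$, the function vanishes on this graph.

Around an arbitrary point of $\Sigma\cap\mathcal U$ choose a polydisc $P\times P'$, with $P'$ a disc, such that $h\ne0$ on $\overline P\times\partial P'$. Over some small closed ball in $P$ all zeros of $h$ are simple. The remainder in the Weierstrass division by $F_k$ vanishes over this ball, hence identically. The last claim follows from the maximum principle on $P'$. □

## 3. Projective submanifolds near a conic

Let $W$ be a finite-dimensional vector space containing $E^*$, so that $C\subset\mathbb P(W)$. For $Y\subset\mathbb P(W)$ let $I_d(Y)$ be the space of forms of degree $d$ vanishing on $Y$. Fix a conic $\kappa$ as in Lemma 2.2. For $Y$ open in $C$, we write $Y_k\to Y$ if the $Y_k=y_k(Y)$ are complex submanifolds of $\mathbb P(W)$, where the $y_k$ are smooth embeddings converging locally in $C^\infty$ to the inclusion.

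**3.1 Lemma.** *Let $\varphi_k\to\varphi$ be holomorphic functions and $\gamma_k\to\gamma$ holomorphic $W$-valued maps on an open subset of $\mathbb C^n$. Assume:*

(i) *$d\varphi\ne0$ on $A:=\{\varphi=0\}$, and $[\gamma]$ is a submersion $A\to C$;*

(ii) *there is a smooth map $\iota$ from $T:=\{\xi\in\widehat\kappa:|\xi|=\varepsilon\}$ to $A$ with $[\gamma(\iota(\xi))]=[\xi]$;*

(iii) *$[\gamma_k]$ has rank $\le m$ on $A_k:=\{\varphi_k=0\}$ in a fixed neighbourhood of $\iota(T)$.*

*Then there are a connected open $Y\supset\kappa$ in $C$ and submanifolds $Y_k\to Y$ with the following property. Every point of $\iota(T)$ is a limit of points $x_k\in A_k$ such that $[\gamma_k]$ maps a neighbourhood of $x_k$ in $A_k$ onto an open subset of $Y_k$.*

*Proof.* Let $Y$ be a thin tubular neighbourhood of $\kappa$ in $C$, and let $\operatorname{pr}:\widetilde T\to Y$ be the pull-back of the circle bundle $T\to\kappa$. By lifting radial paths through the submersion $[\gamma]$, extend $\iota$ to a smooth map $\beta:\widetilde T\to A$ with $[\gamma]\circ\beta=\operatorname{pr}$.

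Let $\nu$ be a smooth retraction onto $C$ of a neighbourhood of $C$ in $\mathbb P(W)$. Near $\beta(\widetilde T)$ the maps $(\varphi_k,\nu\circ[\gamma_k])$ converge in $C^\infty$ to a submersion into $\mathbb C\times C$. After shrinking $Y$, the implicit function theorem gives smooth maps $\beta_k:\widetilde T\to A_k$ with
$$\beta_k\to\beta,\qquad\nu\circ[\gamma_k]\circ\beta_k=\operatorname{pr}.$$

Near the image of $\beta_k$, the map $\nu\circ[\gamma_k]$ has real rank $2m$ on $A_k$. By (iii), $[\gamma_k]$ has the same rank, and hence the same kernel. Therefore $[\gamma_k]\circ\beta_k$ is constant on the circles and equals $y_k\circ\operatorname{pr}$, where $\nu\circ y_k=\operatorname{id}$. Locally $y_k(Y)$ is open in the image of a holomorphic map of constant rank $m$. The assertions follow. □

The next proposition says that the perturbed pieces satisfy as many equations as $C$ does. It is an analytic relative of the extension theorems of Hironaka and Matsumura [9].

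**3.2 Proposition.** *Let $Y\supset\kappa$ be connected and open in $C$, let $Y_k\to Y$, and fix $d\ge1$. Then $\dim I_d(Y_k)\ge\dim I_d(C)$ for large $k$.*

*Proof.* Choose distinct $y,y'\in\kappa$ and small connected open neighbourhoods $\mathcal N,\mathcal N'$ of the identity in $H_y,H_{y'}$. By Lemma 2.2 the sets
$$V_1:=\mathcal N(\kappa\setminus\{y\}),\qquad V_2:=\mathcal N'(\kappa\setminus\{y'\})$$
are open in $C$. Their union $V=\mathcal N\kappa\cup\mathcal N'\kappa\Subset Y$ is connected.

*Every section of $\mathcal O(d)$ over $V$ comes from a form of degree $d$.* A section vanishing to order $>2d$ at $y$ vanishes on all conics $g\kappa$ with $g\in\mathcal N$, and hence on $V$. So $H^0(V,\mathcal O(d))$ has finite dimension. It is a module over the semisimple part of $\mathfrak l^0$, and therefore over the corresponding simply connected group $S$.

View a section $s$ as a homogeneous function on the cone over $V$, and fix a nonzero $\xi$ in this cone. The holomorphic function $g\mapsto(g^{-1}s)(\xi)$ on $S$ equals $s(g\xi)$ near the identity. The stabilizer of $[\xi]$ in $S$ is parabolic, hence connected, so this function defines a section over $C$ extending $s$. By the Borel–Weil theorem $H^0(C,\mathcal O(d))$ is irreducible, and so consists of restrictions of forms.

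*A uniform estimate.* For a form $p$ of degree $d$ and $K\subset Y$, let $\|p\|_{k,K}$ be the supremum of $|p(\xi)|/|\xi|^d$ over $[\xi]\in y_k(K)$. We claim that for every compact $K\subset V$ and every neighbourhood $B$ of $y$ there is a constant $c$ with
$$\|p\|_{k,K}\le c\,\|p\|_{k,B}\quad\text{for all }p\text{ and all large }k.\tag{$*$}$$

First let $K\subset V_1$. A point $x\in K$ lies on some $g\kappa$ with $g\in\mathcal N$. Choose a linear form $\ell$ whose only zero on $g\kappa$ is $y$. The affine manifold $C\cap\{\ell\ne0\}$ is a holomorphic retract of a neighbourhood. Hence, over relatively compact parts of $Y\cap\{\ell\ne0\}$, the $Y_k$ are holomorphic graphs converging to $Y$.

Removing a small disc around $y$ from $g\kappa$ leaves a closed disc that contains $x$ and has its boundary in $B$. Its small $H$-translates cover a neighbourhood of $x$ and have their boundaries in a compact part of $B$. Lift these discs to $Y_k$ and apply the maximum principle to $p/\ell^d$. This gives $(*)$ near $x$, and hence on $K$.

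In the same way the supremum over a compact subset of $V_2$ is controlled by that over a neighbourhood of $y'\in V_1$. This proves $(*)$.

*Conclusion.* Let $B\Subset V$ be an open neighbourhood of $y$. Suppose that $I_d(Y_k)$ has codimension at least $N$ for infinitely many $k$. Since $Y_k$ is connected, we can choose $N$ forms whose pull-backs by $y_k$ are orthonormal in $L^2(B)$. By the mean value inequality they are uniformly bounded on a smaller neighbourhood of $y$. By $(*)$ they are uniformly bounded on every compact subset of $V$.

Montel's theorem, applied in the graph charts, gives limits that are holomorphic sections over $V$. They are still orthonormal, because $B\Subset V$. By the first step, $N\le\operatorname{codim}I_d(C)$. □

**3.3 Lemma.** *Let $W=E^*$ and $I:=I_2(C)$. Let $I_k\to I$ in the Grassmannian, and suppose that the zero set of each $I_k$ in $\mathbb P(W)$ has dimension $\ge m$. Then, for large $k$, $I_k=I_2(g_kC)$ with $g_k\to\operatorname{id}$ in $\operatorname{GL}(W)$.*

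*Proof.* Let $C_k$ be an irreducible component of dimension $\ge m$ of the zero set. For large $k$ it lies in any given neighbourhood of $C$. Near each point of $C$, some $n-1-m$ members of $I$ have independent differentials. Nearby members of $I_k$ define a connected $m$-dimensional graph over a fixed piece of $C$. Locally $C_k$ is contained in this graph, so it contains the graph as soon as it meets it. Since $C$ is compact and connected, $C_k$ is a compact submanifold converging to $C$. It then also converges to $C$ in the Hilbert scheme.

We have $H^1(C,TC)=H^1(C,\mathcal O)=0$ and $H^0(C,\mathcal O(1))=W^*$ by [2]. The Euler sequence and the normal sequence now show that $\mathfrak{gl}(W)$ maps onto the space of sections of the normal bundle of $C$. This is the Zariski tangent space of the Hilbert scheme, so the orbit of $C$ is open there. Thus $C_k=g_kC$, and $I_k\subset I_2(g_kC)$ is an equality for reasons of dimension. □

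## 4. Levi degenerate perturbations of the boundary

We now state the two rigidity theorems. Recall that $D$ is irreducible of rank at least $2$.

**4.1 Theorem.** *Suppose that $D$ is not a Lie ball, and let $a\in\partial D$ be a singular point. Let $\rho_k\to\rho_D$ near $a$, where every $\rho_k$ has Levi rank $\le m$. Then for large $k$ there are biholomorphic maps $f_k\to\operatorname{id}$ and real-analytic functions $u_k\to1$, defined on a fixed neighbourhood of $a$, with*
$$\rho_D\circ f_k=u_k\,\rho_k.$$

**4.2 Theorem.** *Let $\rho_k\to\rho_D$ near $\partial D$, where every $\rho_k$ has Levi rank $\le m$. Then for large $k$ there are biholomorphic maps $f_k\to\operatorname{id}$, defined on a fixed neighbourhood of $\overline D$, such that $\rho_D\circ f_k=u_k\rho_k$ near $\partial D$ with $u_k\to1$. In particular, the perturbed domain bounded by $\{\rho_k=0\}$ is $f_k^{-1}(D)$ and is biholomorphic to $D$.*

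The proofs will be completed at the end of the next section. Here we reduce both theorems to a flatness statement.

**4.3 Definition.** A sequence $F_k\to h$ on $\mathcal U\subset E\times\overline E$ is *admissible* if $\Sigma\cap\mathcal U$ is connected and meets $O_2$, and $\operatorname{rank}B(F_k)\le m+2$ on $\Sigma_k$.

In both theorems the polarizations of the $\rho_k$ are admissible on a suitable neighbourhood of the diagonal of $\{a\}$ or $\partial D$. To see this, remove from a given neighbourhood all components of $\Sigma$ that miss this connected diagonal set. Near a regular point of $\partial D$ the function $\rho_k$ has regular zeros, which form a maximally totally real submanifold of $\Sigma_k$. The minors of order $m+3$ of $B(F_k)$ therefore vanish on the corresponding germ of $\Sigma_k$. Now apply Lemma 2.3 and remove superfluous components again.

The following proposition will be used twice.

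**4.4 Proposition.** *Let $F_k$ be admissible on $\mathcal U$, and let $\gamma_k\to\gamma$ be holomorphic maps $\mathcal U\to W$. Assume:*

(i) *$\gamma=\lambda(z)h_z$ on $\Sigma$, where $\lambda(z):E^*\to W$ is linear, injective and holomorphic in $z$;*

(ii) *$[\gamma_k]$ has rank $\le m$ on the slices of $\Sigma_k$, at all regular zeros where $\gamma_k\ne0$.*

*Fix $d\ge1$. Then every $(a,b)\in\Sigma\cap\mathcal U$ has a neighbourhood $U\times U'$ with the following property. For large $k$, the space $I_k(z)$ of forms $p$ of degree $d$ with $p\circ\gamma_k=0$ on $\Sigma_k\cap(\{z\}\times U')$ depends holomorphically on $z\in U$, and $I_k(z)\to I_d(\lambda(z)C)$ uniformly in the Grassmannian. Moreover, $I_k(z)$ is already determined by the part of the slice near some $(a,w_0)\in O_1$.*

*Proof.* Let $N$ be the codimension of $I_d(\lambda(z)C)$. Form a matrix $A_k$ of holomorphic functions on $\mathcal U$ with one column for each member $p$ of a basis of forms. The entries of this column are $p\circ\gamma_k$ and all its iterated derivatives along the vector fields
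$$(F_k)_{w_i}\,\partial/\partial w_j-(F_k)_{w_j}\,\partial/\partial w_i.$$
At a regular zero, the kernel of $A_k$ consists of the forms that vanish on the image of the germ of the slice. The limit matrix has rank $N$ at every point of $O_1$.

Take $(a',b')\in O_2\cap\mathcal U$ with $\iota$ as in Lemma 2.2, and take a small $\xi\ne0$ in $\widehat\kappa$. In a fixed box around $(a',\iota(\xi))$ the $\Sigma_k$ are graphs with connected slices. For any sequence $z_k\to a'$, apply Lemma 3.1 and Proposition 3.2 to $F_k(z_k,\cdot)$ and $\gamma_k(z_k,\cdot)$. They give $\operatorname{rank}A_k\le N$ on the slice over $z_k$ in this box, for large $k$.

Since the sequence $z_k$ was arbitrary, for each large $k$ the inequality holds over a whole neighbourhood of $a'$. By Lemma 2.3, applied to the minors, it holds on $\Sigma_k\cap\mathcal U'$ for any $\mathcal U'\Subset\mathcal U$ and all large $k$.

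Join $b$ within the slice of $\Sigma\cap\mathcal U$ over $a$ to a point $w_0$ with $(a,w_0)\in O_1$. On $\Sigma_k$, in a fixed neighbourhood of $(a,w_0)$, the rank of $A_k$ is exactly $N$. Its kernel is holomorphic and constant along slices, and it converges to $I_d(\lambda(z)C)$. Call it $I_k(z)$.

If $p(z)\in I_k(z)$ is a holomorphic section, then $p(z)(\gamma_k(z,w))$ vanishes on $\Sigma_k$ near $(a,w_0)$. By Lemma 2.3 it vanishes on $\Sigma_k\cap(U\times U')$, where $U$ is small and $U'$ is a thin neighbourhood of the path. □

A *cone field* is a family $\mathcal C_z=g(z)\widehat C\subset E^*$, where $g$ can locally be chosen holomorphic with values in $\operatorname{GL}(E^*)$. We identify it with the holomorphic map $z\mapsto I_2(\mathcal C_z)$ into the $\operatorname{GL}(E^*)$-orbit of $I_2(C)$. It is *flat* if local biholomorphic maps transform it into the constant field $\widehat C$. Proposition 4.4 for $\gamma_k=(F_k)_z$ and $d=2$, together with Lemma 3.3, gives:

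**4.5 Corollary.** *Let $F_k$ be admissible. Every $(a,b)\in\Sigma\cap\mathcal U$ has a neighbourhood $U\times U'$ such that, for large $k$, there are cone fields $\mathcal C_k\to\widehat C$ on $U$ with $(F_k)_z(z,w)\in\mathcal C_{k,z}$ on $\Sigma_k\cap(U\times U')$. For each $z\in U$, the multiples of these covectors at regular zeros cover a nonempty open subset of $\mathcal C_{k,z}$.*

**4.6 Proposition.** *Let $F_k$ be admissible and Hermitian near $(a,a)$, where $a\in\partial D$ is singular. If the fields $\mathcal C_k$ are flat near $a$, then on a fixed neighbourhood of $(a,a)$*
$$h(f_k(z),f_k(w))=u_k(z,w)F_k(z,w)$$
*for large $k$, with $f_k\to\operatorname{id}$ biholomorphic and $u_k\to1$.*

*Proof.* By (7.3) there are maps $\varphi_k\to\operatorname{id}$ transforming $\mathcal C_k$ into the constant field. For the moment replace $F_k(z,w)$ by $F_k(\varphi_k^{-1}z,w)$, so that $(F_k)_z\in\widehat C$ on $\Sigma_k$.

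Let $\mu:T^*Z\to\mathfrak l^*$ be the moment map, and put $\gamma_k:=\mu(z,(F_k)_z)$. Thus $\gamma_k(\eta)=\eta F_k$, where $\eta\in\mathfrak l$ differentiates in $z$. The nonzero covectors of the invariant cone field form a single $L$-orbit. The map $\mu$ sends it onto the orbit of a highest root vector, and pulls the symplectic form of that coadjoint orbit back to the canonical form, up to sign.

This coadjoint orbit has dimension $2m+2$. Indeed, let $\theta$ be the highest root. The dimension is $2$ plus the number of roots $\beta$ with $\langle\beta,\theta^\vee\rangle=1$. These come in pairs $\beta,\theta-\beta$, of which exactly one belongs to $\mathfrak l^1$, and those in $\mathfrak l^1$ span the tangent space of $C$.

The conormal bundle of the smooth part of $\{F_k(\cdot,w)=0\}$ is Lagrangian and lies in the cone field. So $\mu$ has rank $\le m+1$ on it, and $z\mapsto[\gamma_k(z,w)]$ has rank $\le m$ on this hypersurface. The invariance of $\Sigma$ gives for the limit
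$$\mu(z,h_z)=-\mu'(w,h_w)\quad\text{on }\Sigma,$$
where $\mu'$ is the moment map of $\overline Z$. The map $\mu'$ is linear and injective on each cotangent space.

Therefore Proposition 4.4 applies with the two factors interchanged, with $W=\mathfrak l^*$ and $d=1$. It shows that the vector fields in $\mathfrak l$ tangent to a certain smooth piece of $\{F_k(\cdot,w)=0\}$ form subalgebras $\mathfrak p_k(w)$ that depend holomorphically on $w$. They converge uniformly to the isotropy algebra $\mathfrak l_w$ of $w\in\overline Z$.

A subalgebra $\mathfrak p'$ close to a parabolic subalgebra $\mathfrak p$ in the Grassmannian is conjugate to it. To see this, choose in a Cartan subalgebra of $\mathfrak p$ an element on which the roots take distinct nonzero values. After a small conjugation, $\mathfrak p'$ contains a nearby element of the same Cartan subalgebra. Then $\mathfrak p'$ is the sum of its intersections with this subalgebra and with the root spaces, and closeness forces $\mathfrak p'=\mathfrak p$.

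Hence $\mathfrak p_k(w)=\mathfrak l_{\psi_k(w)}$ with holomorphic maps $\psi_k\to\operatorname{id}$. The algebra $\mathfrak l_{w'}$ is transitive on $\{z:(z,w')\in O_0\}$, so it is tangent to no hypersurface there. Thus $h(z,\psi_kw)$ vanishes on a smooth piece of $\Sigma_k$. By Lemma 2.3, and in the original coordinates,
$$h(\varphi_kz,\psi_kw)=v_k(z,w)F_k(z,w),\qquad v_k\to1.$$

It remains to make the two maps equal. Omit the index $k$ and put $\chi:=\psi\circ\varphi^{-1}$. Since $F$ and $h$ are Hermitian, the map $(\chi,\chi^{-1})$ preserves $\Sigma$ near $(a,a)$. So $\chi$ preserves the constant cone field. By (7.4) it is an element of $L$ close to the identity.

The map $(\chi,\sigma(\chi))$ also preserves $\Sigma$. An open piece of the irreducible hypersurface $\{h(\cdot,w)=0\}$ determines $w$, because its stabilizer in $\mathfrak l$ is $\mathfrak l_w$. It follows that $\sigma(\chi)=\chi^{-1}$.

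Write $\chi=\exp\eta$ with $\eta$ small, and put $g:=\exp(\eta/2)$. Then $\sigma(g)=g^{-1}$, so $(g,g^{-1})$ preserves $\Sigma$. The map $f:=g\circ\varphi=g^{-1}\circ\psi$ has the required property. □

## 5. Flatness of the cone fields

We first show that the double points of $\Sigma$ cannot be smoothed.

**5.1 Lemma.** *Let $F_k$ be admissible. In a fixed neighbourhood of any point of $O_2\cap\mathcal U$, the set $\Sigma_k':=\{F_k=0,\ dF_k=0\}$ is for large $k$ a submanifold converging to $O_2$. The Hessian of $F_k$ is nondegenerate transversally to it.*

*Proof.* Take $q$ as in Lemma 2.2(iii), and choose holomorphic $q_k(z)\in I_2(\mathcal C_{k,z})$ converging to $q$. By Lemma 2.3 the quotients $q_k((F_k)_z)/F_k$ are holomorphic and converge to a unit. So on a fixed neighbourhood
$$|F_k|\le c\,|dF_k|^2.$$

Choose coordinates $(x,y)$ with $O_2=\{x=0\}$. The equation $\partial F_k/\partial x=0$ has a unique solution $x=x_k(y)$, and $x_k\to0$. The functions $g_k(y):=F_k(x_k(y),y)$ tend to $0$ and satisfy $|g_k|\le c|dg_k|^2$ on a fixed ball of radius $2\delta$, with a new constant $c$.

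Let $M_j$ be the supremum of $|g_k|$ on the ball of radius $(1+2^{-j})\delta$. Cauchy's estimate gives $M_{j+1}\le c'4^jM_j^2$, with $c'$ independent of $j$ and $k$. The numbers $a_j:=4^{j+1}c'M_j$ satisfy $a_{j+1}\le a_j^2$, and $a_0<1$ for large $k$. Thus $g_k\equiv0$, and $\Sigma_k'=\{x=x_k(y)\}$. □

Both projections of $\Sigma_k'$ are submersions, since this holds for $O_2$. Let $(z,w)\in\Sigma'_k$. By the Morse lemma, every null vector $v$ of $(F_k)_{zz}(z,w)$ is tangent to a curve through $z$ in $\{F_k(\cdot,w)=0\}$. Differentiating $(F_k)_z$ along this curve gives
$$Q_k(z,w):=\big\{(F_k)_{zz}(v,\cdot):(F_k)_{zz}(v,v)=0\big\}\subset\mathcal C_{k,z}.\tag{5.2}$$
The left side is a nondegenerate quadratic cone in the conormal space at $z$ of the manifold $M_w:=\{z':(z',w)\in\Sigma_k'\}$.

**5.3 Proposition.** *Suppose that $D$ is not a Lie ball. Let $F_k$ be admissible, and let $(a,b)\in\mathcal U$ be a singular point of $\Sigma$. Then $\mathcal C_k$ is flat near $a$ for large $k$.*

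*Proof.* We omit $k$ and use the notation of the Appendix. Let $\nabla$ be a connection as in (7.1). For $0\ne\xi\in\mathcal C_z$, let $K_\xi\subset E$ be the annihilator of the tangent space $T_\xi\mathcal C_z$. Note that $\xi$ vanishes on $K_\xi$.

Let $u:=F(\cdot,w)$ near a regular zero, and put $\xi:=du_z$. Along $\{u=0\}$ the form $du$ lies in $\mathcal C$, and $\nabla$ preserves $\mathcal C$. Hence $\nabla_Xdu\in T_\xi\mathcal C_z$ for $X\in\ker\xi$. For $X,Y\in K_\xi$ we obtain
$$0=d(du)(X,Y)=(\nabla_Xdu)(Y)-(\nabla_Ydu)(X)+\xi(\Theta_1(X,Y))=\xi(\Theta_1(X,Y)).$$
By Corollary 4.5 this holds for an open set of $\xi\in\mathcal C_z$, and hence for all nonzero $\xi$ in the cone. The tensors with this property form an $H$-submodule of $\Lambda^2\mathfrak l^1\otimes\mathfrak l^{-1}$.

This submodule contains none of the generators $e_\alpha\wedge e_{\alpha+\beta}\otimes e_{-\theta}$ from (7.2), where $\beta\perp\theta$. Indeed, take $\xi=e_\theta$. Its tangent space $[\mathfrak l^0,e_\theta]$ is spanned by root vectors whose roots are not orthogonal to $\theta$. So $X=e_{-\alpha}$ and $Y=e_{-\alpha-\beta}$ belong to $K_\xi$, and the generator has a nonzero value on $(X,Y,\xi)$. Since the harmonic module is multiplicity free, $\Theta_1=0$.

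By (7.2) this proves flatness, unless $\mathfrak l=\mathfrak{sl}(l+2,\mathbb C)$ and $E=\mathbb C^2\otimes\mathbb C^l$ with $l\ge3$.

In that case $r=2$, so $(a,b)\in O_2$. The cone field gives a local splitting $\mathcal A\otimes\mathcal B$ of the tangent bundle, with factors of ranks $2$ and $l$, and it consists of the decomposable covectors. The connection $\nabla$ is torsion free and is induced by connections on the factors.

For $F=h$, the cone $Q(z,w)$ in (5.2) consists of the decomposable covectors annihilating $\mathcal A_z\otimes B'$, for a subspace $B'\subset\mathcal B_z$ of codimension $2$. By equivariance, $w\mapsto B'$ is a submersion from the slice of $O_2$ to the Grassmannian.

The same then holds for large $k$. In fact, $\mathbb PQ_k(z,w)$ is a smooth quadric surface in $\mathbb P(\mathcal A_z^*)\times\mathbb P(\mathcal B_z^*)$, and by closeness its first projection is not constant. Every line of the Segre variety lies in a fibre of one of the two projections. So the surface is the product of $\mathbb P(\mathcal A_z^*)$ with a line.

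Consequently the tangent bundle of $M_w$ has the form $\mathcal A\otimes\mathcal B'$. Its second fundamental form is
$$\mathrm{II}(X,s\otimes t)=s\otimes(\nabla_Xt\bmod\mathcal B').$$
It is symmetric. Taking $X=s'\otimes t'$ with $s,s'$ independent, we see that it vanishes. Thus $M_w$ is totally geodesic, and $R(X,Y)X'\in\mathcal A_z\otimes B'$ whenever $X,Y,X'\in\mathcal A_z\otimes B'$.

The same is true for $\Theta_2$ in place of $R$. Indeed, view tangent vectors as maps $\mathcal A_z^*\to\mathcal B_z$. The additional terms in (7.1) are sums of matrix products of the form $\pm(Y\eta X'+X'\eta Y)$, and these have their range in $B'$.

This algebraic condition on $\Theta_2$ holds for an open set of $B'$, hence for all $B'$ of codimension $2$. Since $l\ge3$, taking intersections shows that it holds for every line $B'\subset\mathcal B_z$.

In terms of matrix units, the remaining generator in (7.2) is $E_{23}\wedge E_{13}\otimes E_{l+2,3}$. It violates the condition for $X=E_{32}$ and $Y=X'=E_{31}$. Hence $\Theta_2=0$, and $\mathcal C$ is flat. □

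**Proof of Theorem 4.1.** Combine Propositions 5.3 and 4.6. □

**Proof of Theorem 4.2.** Let $F_k$ be the polarizations. Cover $\partial D$ by finitely many balls $U_i'\Subset U_i$ such that Corollary 4.5 provides cone fields on $U_i$ containing $(F_k)_z$ along $\Sigma_k\cap(U_i\times U_i)$.

If $\overline{U_i'}\cap\overline{U_j'}$ meets $\partial D$, then $U_i\cap U_j$ contains a regular boundary point. Near that point the Gauss images determine both fields, so the fields agree on $U_i\cap U_j$. The other intersections avoid a fixed neighbourhood of $\partial D$. We thus obtain cone fields $\mathcal C_k\to\widehat C$ on a fixed neighbourhood of $\partial D$.

Use an affine chart of the Grassmannian centred at $I_2(C)$. By Hartogs' theorem and the maximum principle, the $\mathcal C_k$ extend to a fixed convex neighbourhood $D'$ of $\overline D$ and still converge. By the identity theorem their values stay in the orbit of $I_2(C)$.

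We claim that $\mathcal C_k$ is flat on $D'$. It suffices to prove this on some open subset. If $D$ is not a Lie ball, this is Proposition 5.3.

Let $D$ be a Lie ball. Then $\mathcal C_k$ is a holomorphic conformal structure. By (2.1), near the diagonal of the Shilov boundary $\partial_sD$ the orbit $O_2$ is the graph of $\tau(z)=(z^*)^{-1}$. By Lemma 5.1, $\Sigma'_k$ is the graph of an antiholomorphic map $\tau_k\to\tau$ near $\partial_sD$. It is an involution, because $F_k$ is Hermitian.

By (5.2) the conformal structure is represented by $(F_k)_{zz}(z,\tau_kz)$. The kernel of the full Hessian is the graph of $d\tau_k$. So at $(z,\tau_kz)$ we have
$$(F_k)_{zz}(v,v)=(F_k)_{ww}(d\tau_kv,d\tau_kv).$$
Together with Hermitian symmetry this shows that $\tau_k$ preserves the null cones.

The line $\ell(t)=e_1+te_2$ is a null geodesic of the constant structure. It lies in $\overline D$ for $|t|\le1$ and in $\partial_sD$ for $|t|=1$, and $\tau(\ell(t))=\ell(1/\bar t)$.

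In coordinates near $\ell(1)$ in which $\tau$ is antilinear, the map $\frac12(\operatorname{id}+\tau\circ\tau_k)$ conjugates $\tau_k$ to $\tau$. So $\tau_k$ has fixed points converging to $\ell(1)$. At these points there are $\tau_k$-invariant null directions converging to that of $\ell$. They determine null geodesics $\ell_k\to\ell$ on a fixed disc of radius greater than $1$. The involution $\tau_k$ preserves $\ell_k$ near $t=1$. By continuation, $\tau_k\circ\ell_k=\ell_k\circ\vartheta_k$ near the unit circle, where $\vartheta_k$ is an antiholomorphic involution close to $t\mapsto1/\bar t$.

Choose a thin $\vartheta_k$-invariant annulus $A$ around the fixed circle of $\vartheta_k$, and let $A'$ be the open disc bounded by its outer boundary. Glue a thin neighbourhood of $\ell_k(A')$ to its complex conjugate by means of $\tau_k$, along a neighbourhood of $\ell_k(A)$. We obtain a complex manifold with a holomorphic conformal structure, in which the two discs form a null geodesic isomorphic to $\mathbb P^1$.

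Belgun's theorem [1] states that a connected complex conformal manifold of dimension $\ge3$ with an immersed rational null geodesic is conformally flat. No compactness of the manifold is required. This proves the claim.

Now Proposition 4.6 gives maps $f_k$ near one singular boundary point. They transform $\mathcal C_k$ into the constant field. By (7.3) and (7.4) they extend to a fixed neighbourhood of $\overline D$ and converge there to the identity. In particular they are injective on a slightly smaller neighbourhood for large $k$. By Lemma 2.3, $h(f_kz,f_kw)/F_k(z,w)$ is holomorphic near the whole diagonal of $\partial D$ and converges to $1$. □

## 6. Examples and applications

The varieties $C$ and the Levi ranks $m$ are as follows.

| $E$ | $C$ | $m$ |
|---|---|---|
| $p\times q$-matrices | $\mathbb P^{p-1}\times\mathbb P^{q-1}$ | $p+q-2$ |
| skew $p\times p$-matrices | Grassmannian of $2$-planes in $\mathbb C^p$ | $2p-4$ |
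| symmetric $p\times p$-matrices | Veronese image of $\mathbb P^{p-1}$ | $p-1$ |
| spin factor of dimension $n$ (Lie ball) | quadric | $n-2$ |
| exceptional, dimension $16$ | spinor variety | $10$ |
| exceptional, dimension $27$ | complex Cayley plane | $16$ |

Let $E=E_1\oplus E_{1/2}$ be the Peirce decomposition for $c_r$, and write $z=(z',z'')$. Let $N$ be the generic norm of the formally real Jordan algebra $V=\{x\in E_1:x^*=x\}$, and let $\Omega$ be its positive cone. The Cayley transformation realizes $D$ as a Siegel domain $\{z'+z'^*-\Phi(z'',z'')\in\Omega\}$. Put
$$\rho_0(z):=N\big(z'+z'^*-\Phi(z'',z'')\big),$$
and give $z'$ weight $2$ and $z''$ weight $1$.

**6.1 Theorem.** *Suppose that $D$ is not a Lie ball. Let $\rho$ be a real-analytic germ at $0$ of Levi rank $\le m$ such that $\rho-\rho_0$ contains only terms of weight $>2r$. Then $\rho_0\circ f=u\rho$ for a biholomorphic germ $f:(E,0)\to(E,0)$ and a unit $u$.*

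*In particular, let $V$ be a simple formally real Jordan algebra of rank $r\ge3$. Then every real-analytic hypersurface germ $N(\operatorname{Re}z)+O(|z|^{r+1})=0$ of Levi rank $\le m$ is biholomorphic to the tube $N(\operatorname{Re}z)=0$.*

*Proof.* The Cayley transformation takes $0$ to a Shilov boundary point of $D$, which is singular, and takes $\rho_0$ to a unit multiple of $\rho_D$. For $t\to0$ the functions $t^{-2r}\rho(t^2z',tz'')$ converge to $\rho_0$. Apply Theorem 4.1 for one small $t$ and undo the dilation. This gives $\rho_0\circ f=u\rho$ near $0$.

Since $\rho$ vanishes to order $r$ at $0$, so does $\rho_0$ at $f(0)$. The map $z\mapsto z'+z'^*-\Phi(z'',z'')$ is a submersion onto $V$, and $N$ has multiplicity $r$ only at $0$. So $f(0)$ lies in the zero set of this map. The Heisenberg translations preserve $\rho_0$ and are transitive on that set. Hence we can arrange $f(0)=0$. □

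We now turn to the excluded case. Let $g$ be a germ of a real-analytic Lorentz metric at $0\in\mathbb R^n$, $n\ge3$, extended holomorphically to $\mathbb C^n$. Let $\Gamma_g(z,\zeta)$ be its squared geodesic distance, and put
$$X_g:=\{z\in\mathbb C^n:\Gamma_g(z,\bar z)=0\}.$$
Thus $X_g$ consists of the points that are joined to their conjugates by a complex light ray. For flat $g$ it is the tube over the light cone. For a related construction on unit tangent bundles see [19].

**6.2 Theorem.** *Every $X_g$ is Levi degenerate at all its smooth points. Conversely, let $q$ be a Lorentz form on $\mathbb R^n$, $n\ge3$, and let $\rho=q(\operatorname{Im}z)+O(|z|^3)$ be a real-analytic germ with everywhere Levi degenerate zero set. Then this zero set is biholomorphic to some $X_g$. The biholomorphic germs $(X_g,0)\to(X_{g'},0)$ are exactly the holomorphic extensions of the conformal germs $(\mathbb R^n,g,0)\to(\mathbb R^n,g',0)$.*

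*Proof.* The function $\Gamma:=\Gamma_g$ is symmetric and has real coefficients. So $\Gamma(z,\bar z)$ is real, with leading term $-4g_0(\operatorname{Im}z,\operatorname{Im}z)$. The Gauss lemma gives $g^{-1}(\Gamma_z,\Gamma_z)=4\Gamma$. Hence the Gauss image of each slice lies in a quadric, and the Levi rank is at most $n-2$.

Conversely, let $F$ be the polarization of $\rho$. Rescale as in the previous proof and apply Corollary 4.5 and Lemma 5.1 for the Lie ball. Scaling back, we obtain a cone field $\mathcal C$ near $0$ with $F_z\in\mathcal C$ on $\{F=0\}$. The singular locus of $\{F=0\}$ is the graph of an antiholomorphic involution fixing $0$.

Choose coordinates in which this involution is $z\mapsto\bar z$, and put $G(z,\zeta):=F(z,\bar\zeta)$. Then $G$ is holomorphic and vanishes to second order on the diagonal. So $g_z:=G_{zz}(z,z)=G_{\zeta\zeta}(z,z)$ is a holomorphic metric. It is real on $\mathbb R^n$ by Hermitian symmetry, and Lorentzian there up to sign. By (5.2), $\mathcal C$ is its field of null covectors.

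Fix $\zeta$ and put $u:=G(\cdot,\zeta)$. The gradient of $u$ is null along $\{u=0\}$. It is therefore tangent to this hypersurface, and its integral curves there are null geodesics up to parametrization. Its linear part at $\zeta$ is the identity. By Poincaré's linearization theorem these curves extend smoothly through $\zeta$.

Thus $\Gamma_g(\cdot,\zeta)$ vanishes on $\{u=0\}$ near $\zeta$. By the Morse lemma with parameters, $\{u=0\}$ is an irreducible quadratic cone in a neighbourhood of fixed size. So $G$ divides $\Gamma_g$ near the origin. Both vanish to order two, and the quotient is a unit.

Finally, let $f:(X_g,0)\to(X_{g'},0)$ be biholomorphic, and put $\bar f(\zeta):=\overline{f(\bar\zeta)}$. Then $(f,\bar f)$ maps the irreducible germ $\{\Gamma_g=0\}$ onto $\{\Gamma_{g'}=0\}$. It preserves their singular locus, which is the diagonal, so $f=\bar f$. It also preserves the tangent cones along the diagonal, so $f$ is conformal. Conversely, conformal maps preserve null geodesics, and hence map $X_g$ to $X_{g'}$. □

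Rescaling a metric that is not conformally flat shows that Theorems 4.1 and 6.1 fail for every Lie ball. The singularity of the point $a$ in Theorem 4.1 is essential as well.

**6.3 Remark.** Let $D$ be of tube type, so that $\{N=0\}$ is the cone dual to $C$. Take a real-analytic $m$-dimensional germ $Y\subset\mathbb P(V^*)$ that is close to a germ of real points of $C$ but lies in no projective transform of $C$. Such germs exist, because the transforms of $C$ form a finite-dimensional family. The cone dual to $Y$ contains a hypersurface close to a smooth piece of $\partial\Omega$. The tube over this hypersurface has the complexification of $Y$ as its Gauss image, and so has Levi rank $m$. The projective class of the Gauss image is a biholomorphic invariant. Hence this tube is not equivalent to any piece of $\partial D$.

## 7. Appendix: Curvature of cone fields

We collect the known facts used above. See [18], [14] and [4, Sections 3.1, 3.3, 4.1 and 5.2].

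The group $H$ is the identity component of the linear automorphism group of $\widehat C$, so a cone field is locally a holomorphic $H$-structure. Since $r\ge2$, this structure has a canonical normal Cartan connection modelled on $Z$. The coefficients of the connection depend holomorphically on finitely many derivatives of a frame. Identify $E=\mathfrak l^{-1}$ and $E^*=\mathfrak l^1$. The curvature is $\Theta=\Theta_1+\Theta_2+\Theta_3$, where $\Theta_j$ takes values in $\Lambda^2\mathfrak l^1\otimes\mathfrak l^{j-2}$.

**(7.1)** Locally there is a linear connection $\nabla$ that preserves the structure and has torsion $\Theta_1$. If $\Theta_1=0$, then
$$\Theta_2(X,Y)=R(X,Y)+[PX,Y]-[PY,X],$$
where $R$ is the curvature of $\nabla$ and $P$ is a tensor with values in $\operatorname{Hom}(\mathfrak l^{-1},\mathfrak l^1)$.

**(7.2)** The first $\Theta_j$ that does not vanish identically takes values in Kostant's harmonic module. Let $\alpha$ be the simple root defining the grading, and let $\theta$ be the highest root. The harmonic module is a sum of pairwise non-isomorphic irreducible $H$-modules, one for each simple root $\beta$ adjacent to $\alpha$. The module belonging to $\beta$ is generated by
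$$e_\alpha\wedge e_{\alpha+\beta}\otimes e_{-s_\alpha s_\beta\theta}.$$

Suppose that $Z$ is not a quadric. The extended Dynkin diagrams show that $\alpha$ and $\beta$ are both orthogonal to $\theta$, so that the last factor is $e_{-\theta}\in\mathfrak l^{-1}$. Up to diagram symmetry there is one exception, namely $\mathfrak l=\mathfrak{sl}(l+2,\mathbb C)$ with $l\ge3$, $\alpha=\alpha_2$ and $\beta=\alpha_1$. In that case the last factor is $E_{l+2,3}\in\mathfrak l^0$.

**(7.3)** The cone field is flat if and only if $\Theta=0$. On a convex domain there is then a locally biholomorphic developing map into $Z$ that transforms it into the invariant field. This map is obtained by solving linear differential equations along rays. Hence, if flat cone fields converge to the constant one, their developing maps can be chosen to converge to the inclusion.

**(7.4)** A biholomorphic map between connected open subsets of $Z$ that preserves the invariant cone field extends to an automorphism of $Z$. If such maps converge to the identity on a fixed open set, their extensions eventually lie in $L$ and converge to the identity there.
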